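\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newcommand\NN{{\mathbb N}}
\newcommand\cH{{\mathcal H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Countable unitary duals and compact orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact metrizable group has countably many irreducible unitary representations. By an example of Fell, a noncompact group can have this property too. This raises the problem of describing all second countable locally compact groups with countable dual.

We prove that such a group is the union of an increasing sequence of compact open subgroups. In particular, it is compact whenever it is compactly generated. Adding a condition on the branching rules of these subgroups, we obtain a necessary and sufficient criterion and a parametrization of the dual. The proof rests on a theorem about nonsingular actions: if a Koopman representation of a compactly generated group has countable support, then almost all orbits are compact.

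The criterion is sharp in two respects. Every second countable union of an increasing sequence of compact open subgroups is a closed cocompact subgroup of a group with countable dual, and the branching condition cannot be replaced by a Borel condition.
\end{abstract}

\maketitle

\section{Introduction}

For a compact metrizable group $K$, the Peter--Weyl theorem provides the decomposition
\[
 {\rm L}^2(K) \simeq \bigoplus_{\sigma \in \widehat K} \cH_\sigma \otimes \overline{\cH_\sigma}~.
\]
Since ${\rm L}^2(K)$ is separable, the unitary dual $\widehat K$ is countable. The converse statement, a conjecture usually attributed to Kakutani, holds for abelian groups and for Lie groups, but fails in general. Fell's counterexample, recorded in \cite{Ba}, is the group
\begin{equation} \label{eqn:fell}
 \mathbb{Q}_p \rtimes \mathbb{Z}_p^\times = \bigcup_{n \ge 0} \left( p^{-n}\mathbb{Z}_p \rtimes \mathbb{Z}_p^\times \right) .
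\end{equation}
Its dual is countable because the compact group $\mathbb{Z}_p^\times$ has only countably many orbits in the character group of $\mathbb{Q}_p$.

Groups with countable dual were studied further in \cite{Wa,MP,Ta}; see also \cite[Section 1.D]{BH}. The problem of characterizing them belongs to the open problems on totally disconnected groups, cf.\ \cite{CM}. The group (\ref{eqn:fell}) is exhausted by compact open subgroups, and so are the other known examples. To our knowledge it has remained undecided whether this is necessary, or even whether a noncompact, compactly generated group can have a countable dual. We answer both questions and deduce a characterization of the groups with countable dual.

Section \ref{sect:exhaust} treats groups exhausted by compact open subgroups and states the characterization (Theorem \ref{thm:main_grp}). The substantial part of it is the existence of the exhaustion. This is a special case of Theorem \ref{thm:main}, a statement about arbitrary nonsingular actions, which is formulated in Section \ref{sect:actions} and proved in Section \ref{sect:proof}. The last section shows that neither of the two conditions in the characterization can be improved in its kind (Theorems \ref{thm:embed} and \ref{thm:nonborel}).

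\section{Groups exhausted by compact open subgroups} \label{sect:exhaust}

Throughout, $G$ is a second countable locally compact group with a left Haar measure $dg$ and modular function $\Delta$. Representations are unitary and strongly continuous, and finite sets count as countable. The {\bf support} of a representation $\pi$ is the set $\supp \pi \subset \widehat G$ of classes of irreducible representations weakly contained in $\pi$. It is the spectrum of the separable $C^*$-algebra $\pi(C^*(G))$. The support of the left regular representation is the {\bf reduced dual} $\widehat G_r$. We refer to \cite{Di,BHV} for these notions.

\begin{defn}
An {\bf exhaustion} of $G$ is a sequence $K_0 \subset K_1 \subset \ldots$ of compact open subgroups with union $G$. The group $G$ is called {\bf regionally elliptic} if it has an exhaustion.
\end{defn}

\begin{rem} \label{rem:amenable}
Regional ellipticity passes to closed subgroups, and a compactly generated regionally elliptic group is compact. A regionally elliptic group is amenable, and therefore satisfies $\widehat G = \widehat G_r$ \cite[Appendix G]{BHV}.
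\end{rem}

The {\bf branching diagram} of an exhaustion is the following graph. Its vertices of level $n$ are the elements $\sigma \in \widehat{K_n}$, each realized on a fixed finite-dimensional space $\cH_\sigma$. For $\sigma \in \widehat{K_n}$ and $\sigma' \in \widehat{K_{n+1}}$, choose $K_n$-equivariant isometries $J : \cH_\sigma \to \cH_{\sigma'}$ whose ranges are mutually orthogonal and span the $\sigma$-isotypic subspace of $\cH_{\sigma'}$. These are the edges from $\sigma$ to $\sigma'$; their number is the multiplicity of $\sigma$ in $\sigma'|_{K_n}$.

A {\bf path} is an infinite sequence $p = (\sigma_0,J_0,\sigma_1,J_1,\ldots)$, where $\sigma_n$ has level $n$ and $J_n$ is an edge from $\sigma_n$ to $\sigma_{n+1}$. Two paths are {\bf tail equivalent} if they agree from some level on. Each vertex is the endpoint of finitely many edges, so tail equivalence classes are countable.

Given a path $p$, let $\cH_p$ be the Hilbert space inductive limit of the $\cH_{\sigma_n}$, with canonical isometries $\iota_n^p : \cH_{\sigma_n} \to \cH_p$. The $\sigma_n$ combine to a representation $\pi_p$ of $G$ on $\cH_p$. It is continuous because its restriction to the open subgroup $K_0$ is. The next lemma is a version of the path model for AF algebras \cite{Br,SV}. We prove it for completeness.

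\begin{lemma} \label{lem:paths}
Let $(K_n)$ be an exhaustion of $G$.
\begin{enumerate}
\item[(a)] Each $\pi_p$ is irreducible, and $\pi_p \simeq \pi_q$ iff $p$ and $q$ are tail equivalent.
\item[(b)] If there are only countably many paths, then every nonzero representation of $G$ contains some $\pi_p$.
\end{enumerate}
In particular, $\widehat G$ is countable iff the branching diagram has countably many paths.
\end{lemma}

\begin{proof}
(a) If $B$ commutes with $\pi_p(G)$, then $(\iota_n^p)^* B \iota_n^p$ is a scalar by Schur's lemma. The ranges of the $\iota_n^p$ increase and have dense union. Hence the scalar is independent of $n$, and $B$ is scalar.

Tail equivalent paths clearly give equivalent representations. Conversely, let $V : \cH_p \to \cH_q$ be a unitary intertwiner. The operators $V_n = (\iota_n^q)^* V \iota_n^p$ are $K_n$-equivariant, they are nonzero for all large $n$, and
\[
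 V_n = (J_n^q)^* \, V_{n+1} \, J_n^p ~.
\]
Thus, for large $n$, the two paths have the same vertices, $V_{n+1}$ is scalar, and $(J_n^q)^* J_n^p \neq 0$. Distinct edges have orthogonal ranges, so $J_n^p = J_n^q$.

(b) Let $\pi$ be a nonzero representation. For $\sigma \in \widehat{K_n}$, write the $\sigma$-isotypic subspace of $\pi|_{K_n}$ as $\cH_\sigma \otimes \mathcal{M}_\sigma$. For a finite path $\gamma = (\sigma_0,J_0,\ldots,\sigma_n)$ put $J_\gamma = J_{n-1} \cdots J_0$, and let $P_\gamma$ be the projection onto $J_\gamma(\cH_{\sigma_0}) \otimes \mathcal{M}_{\sigma_n}$. Then $P_\gamma = \pi|_{K_n}(e_\gamma)$, where $e_\gamma \in C(K_n)$ has Fourier transform $J_\gamma J_\gamma^*$ at $\sigma_n$ and zero elsewhere. In a representation $\sigma' \in \widehat{K_{n+1}}$, the function $e_\gamma$ acts as $\sum_J J J_\gamma J_\gamma^* J^*$, with $J$ running through the edges from $\sigma_n$ to $\sigma'$. It follows that $P_\gamma$ is the sum of the $P_{\gamma'}$ over all extensions $\gamma'$ of $\gamma$ by one edge. The projections belonging to paths of length zero add up to the identity.

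Fix a unit vector $\xi$. By Kolmogorov's extension theorem, there is a probability measure on the set of paths giving mass $\|P_\gamma \xi\|^2$ to the paths beginning with $\gamma$. The set of paths is countable, so this measure has an atom $p = (\sigma_0,J_0,\ldots)$. Let $\gamma_n$ be the initial segments of $p$. The ranges of the $P_{\gamma_n}$ then have nonzero intersection. The intersection is $K_0$-invariant and $\sigma_0$-isotypic, so there is a $K_0$-equivariant isometry $I_0$ from $\cH_{\sigma_0}$ into it. By Schur's lemma, $I_0 v = J_{\gamma_n} v \otimes u_n$ for a unit vector $u_n \in \mathcal{M}_{\sigma_n}$. Put $I_n v = v \otimes u_n$ for $v \in \cH_{\sigma_n}$. The $K_n$-equivariant isometries $I_n$ and $I_{n+1} J_n$ agree on the range of $J_{\gamma_n}$, hence everywhere, as $\sigma_n$ is irreducible. Thus the $I_n$ define an embedding of $\pi_p$ into $\pi$.
\end{proof}

The lemma says nothing about groups without an exhaustion. For these, the earlier results give only partial information. Baggett \cite{Ba} proved that a group with discrete dual is compact, and that countability of the dual suffices for Lie groups. Consequently, a group with countable dual has a compact open subgroup; see also \cite[Section 6]{Wa}. But every totally disconnected group has such a subgroup. We understand that amenability of groups with countable dual was observed by M.~Kalantar (cf.\ \cite{CM}), and we claim no novelty for this consequence of our results. Amenability still leaves room for many noncompact, compactly generated groups. None of these earlier results is used in the proof of our characterization, which reads as follows.

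\begin{thm} \label{thm:main_grp}
For a second countable locally compact group $G$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\widehat G$ is countable.
\item[(b)] $\widehat G_r$ is countable.
\item[(c)] $G$ is regionally elliptic, and the branching diagram of some (equivalently, every) exhaustion has countably many paths.
\end{enumerate}
In this case, $p \mapsto \pi_p$ induces a bijection from the set of tail equivalence classes onto $\widehat G$. In particular, a compactly generated group with countable reduced dual is compact.
\end{thm}

In view of Lemma \ref{lem:paths} and Remark \ref{rem:amenable}, it only remains to show that (b) implies regional ellipticity. The argument makes no use of the freeness or transitivity of the action of $G$ on itself, so we present it for general actions.

\section{Nonsingular actions and the main result} \label{sect:actions}

Let $X$ be a standard Borel space with a jointly Borel left action of $G$, and let $m$ be a nonzero $\sigma$-finite quasi-invariant measure on $X$. The {\bf Koopman representation} on ${\rm L}^2(X,m)$ is given by
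\[
 \kappa(g)\xi(x) = \left( \frac{d g_* m}{dm}(x) \right)^{1/2} \xi(g^{-1}x) ~.
\]
It is strongly continuous \cite[Proposition A.6.1]{BHV}, and up to equivalence it depends only on the class of $m$.

Fix a compact symmetric neighborhood $S$ of the identity in $G$, and let $G_S = \bigcup_n S^n$ be the open subgroup it generates. Fix also a function $f \in C_c(G)$ with
\begin{equation} \label{eqn:f}
 f \ge 0~, \quad f > 0 \mbox{ on } S~, \quad \supp f \subset G_S~, \quad f = f^*~, \quad \int_G f(g)\,dg = 1~,
\end{equation}
where $f^*(g) = \Delta(g)^{-1} f(g^{-1})$. To obtain one, take $f_0$ with the first three properties and normalize $f_0 + f_0^*$. The averaging operator
\[
 T = \kappa(f) = \int_G f(g) \kappa(g) \, dg
\]
is self-adjoint, and its spectrum $\Sigma$ is contained in $[-1,1]$.

We measure the size of $\Sigma$ by polynomial approximation. For $d \ge 1$, let
\[
 e_d(\Sigma) = \inf_{a_1,\ldots,a_d \in [-1,1]} ~\sup_{t \in \Sigma} ~\prod_{i=1}^d |t-a_i| ~.
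\]
This sequence is submultiplicative, so that we may define the {\bf capacity}
\[
 \capa \Sigma = \lim_{d \to \infty} e_d(\Sigma)^{1/d} = \inf_{d \ge 1} e_d(\Sigma)^{1/d} ~.
\]
It equals the logarithmic capacity of potential theory \cite[Section 5.5]{Ra}, but we shall need only the definition.

\begin{thm} \label{thm:main}
In the situation just described, consider the following properties:
\begin{enumerate}
\item[(a)] $\kappa(C^*(G))$ consists of compact operators.
\item[(b)] $\supp \kappa$ is countable.
\item[(c)] $\capa \Sigma = 0$.
\item[(d)] There is $N \in \NN$ such that $G_S\, x = S^N x$ for $m$-almost every $x \in X$.
\end{enumerate}
Then $(a) \Rightarrow (b) \Rightarrow (c) \Rightarrow (d)$.

If $G_S = G$ and the action is ergodic, all four properties are equivalent. They then hold iff $m$ is concentrated on a single orbit with cocompact stabilizers.
\end{thm}

This theorem completes the proof of Theorem \ref{thm:main_grp}. Indeed, take $X = G$ with Haar measure. If $\widehat G_r$ is countable, then (d) shows that $G_S$ is compact for every $S$. Letting $S$ run through an increasing sequence of compact symmetric identity neighborhoods covering $G$, we obtain an exhaustion.

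\section{Proof of Theorem \ref{thm:main}} \label{sect:proof}

By \cite[Theorem 3.2]{Va}, $X$ is equivariantly Borel isomorphic to an invariant Borel subset of a compact metrizable space with a continuous $G$-action. We may therefore assume that $X$ is such a compact space, and that $m$ is a probability measure. The topological support of $m$ is closed, invariant and conull. After replacing $X$ by it, every nonempty open subset of $X$ has positive measure.

\subsection{Proof of $(a) \Rightarrow (b) \Rightarrow (c)$}

A separable $C^*$-algebra of compact operators is a countable direct sum of elementary algebras, and thus has countable spectrum. This is $(a) \Rightarrow (b)$.

Assume (b). We first show that $\Sigma$ is countable, by an argument familiar from the theory of scattered $C^*$-algebras \cite{Je}. Let $t \in \Sigma \setminus \{0\}$. Evaluation at $t$ is a pure state of the $C^*$-algebra generated by $T$, and it extends to a pure state $\omega$ of $\kappa(C^*(G))$. Since $\omega(T) = t$ and $\omega(T^2) = t^2$, the cyclic vector of the associated representation $\pi \in \supp \kappa$ is an eigenvector of $\pi(f)$ with eigenvalue $t$. Each $\pi \in \supp \kappa$ acts on a separable space, so the self-adjoint operator $\pi(f)$ has countably many eigenvalues. Hence $\Sigma$ is countable.

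Write $\Sigma = \{t_1,t_2,\ldots\}$, with repetitions allowed. The continuous functions
\[
 u_k(t) = \prod_{i=1}^k \left( \frac{|t-t_i|}{2} \right)^{2^{-i}}
\]
are bounded by $1$ on $\Sigma$ and decrease to zero there. By Dini's theorem, the convergence is uniform. The polynomial $Q(t) = \prod_{i \le k} (t-t_i)^{2^{k-i}}$ has degree $d = 2^k-1$, and $|Q| = 2^d u_k^{2^k} \le (2u_k)^d$ on $\Sigma$. Thus $\capa \Sigma \le 2 \sup_\Sigma u_k$ for every $k$, which proves (c).

\subsection{Proof of $(c) \Rightarrow (d)$}

The model is the adjacency operator of an infinite connected graph of bounded degree. A monic polynomial of degree $d$ in this operator has a matrix entry of size at least one between any two vertices at distance $d$. Hence it cannot be small on the spectrum. For Jacobi matrices, this is a classical capacity estimate (see \cite{Si}), and the combination of finite propagation with polynomial approximation also underlies \cite{Ca,DMS}. In our setting there are no matrix entries, and the powers of $T$ can be very small near the boundary of their range of propagation. We therefore compare a higher power $T^M$, with $M$ of the order of $d$, to the polynomials of degree less than $d$.

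The lower bound for this power comes from an inequality of Harnack type. Since the interiors of the sets $S^n$ cover $G_S$, we can fix $r \ge 1$ with $\supp f \subset S^r$.

\begin{lemma} \label{lem:harnack}
There is $C \ge 1$ such that for all $n \ge 1$, all $g \in S^n$ and all nonnegative $\xi \in {\rm L}^2(X,m)$,
\[
 0 \le T \kappa(g) \xi \le C^n \, T^{rn+1} \xi \quad \mbox{almost everywhere.}
\]
\end{lemma}

\begin{proof}
For bounded operators, write $B \preceq B'$ if $B'-B$ maps nonnegative functions to nonnegative functions. This relation is preserved by taking adjoints, and by multiplication from either side with an operator $B'' \succeq 0$. We have $\kappa(g) \succeq 0$ for all $g \in G$, and thus $\kappa(\varphi) \succeq 0$ for all nonnegative $\varphi \in {\rm L}^1(G)$.

By (\ref{eqn:f}), the convolution power $f^{*(r+1)}$ is continuous, nonnegative, and strictly positive on the compact set $S^{r+1}$. For $s \in S$, the translate $f(s^{-1}\,\cdot)$ is supported in $S^{r+1}$ and bounded by $\|f\|_\infty$. So there is $C \ge 1$ with $f(s^{-1}\,\cdot) \le C f^{*(r+1)}$ for all $s \in S$. This gives $\kappa(s) T \preceq C T^{r+1}$. Taking adjoints and using $S = S^{-1}$, we get
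\[
 T\kappa(s) \preceq C T^{r+1} \qquad (s \in S)~,
\]
which is the case $n=1$. If the assertion holds for $g \in S^n$, then for $s \in S$,
\[
 T \kappa(gs) \preceq C^n T^{rn} \, T \kappa(s) \preceq C^{n+1} T^{r(n+1)+1} ~. \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:lower}
Let $d \ge 1$ and $n = r(d+1)+1$. If $G_S\, x \neq S^{n-1}x$ for some $x \in X$, then
\[
 e_d(\Sigma) \ge (2^r C)^{-n} ~.
\]
\end{lemma}

\begin{proof}
If $S^n x = S^{n-1} x$, then induction gives $G_S\, x = S^{n-1}x$. Hence there is $g \in S^n$ with $gx \notin S^{n-1}x$. There is an open neighborhood $U$ of $x$ such that
\begin{equation} \label{eqn:disjoint}
 gU \cap S^{n-1} U = \emptyset ~.
\end{equation}
Otherwise we would have $g x_k = s_k y_k$ with $x_k, y_k \to x$ and $s_k \in S^{n-1}$, and a limit point $s \in S^{n-1}$ of $(s_k)$ would satisfy $gx = sx$. Put
\[
 \xi = \mathbf{1}_U~, \quad \xi' = \kappa(g)\xi~, \quad \eta = T\xi~, \quad \eta' = T\xi' ~.
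\]
These are nonnegative functions, and $\xi,\xi'$ are nonzero because $m(U)>0$. The integrand in $\langle T\xi,\xi \rangle = \int_G f(h) \langle \kappa(h)\xi,\xi \rangle \, dh$ is continuous, nonnegative, and positive at the identity. Hence $\eta \ne 0$, and likewise $\eta' \ne 0$.

By (\ref{eqn:disjoint}), $\langle \kappa(h)\xi,\xi' \rangle = 0$ for all $h \in S^{n-1}$. For $0 \le j < d$, the function $f^{*(j+2)}$ is supported in $S^{r(d+1)} = S^{n-1}$, and therefore
\begin{equation} \label{eqn:orth}
 \langle T^j \eta, \eta' \rangle = \langle T^{j+2} \xi, \xi' \rangle = 0 \qquad (0 \le j < d)~.
\end{equation}

Now let $M = rn$, and note that $M \ge d$. We apply Lemma \ref{lem:harnack} once to $g$ and $\xi$, and once to $g^{-1}$ and $\xi'$. This yields
\[
 \eta' \le C^n T^M \eta~, \qquad \eta \le C^n T^M \eta' ~.
\]
Take the scalar product of the first inequality with $\eta'$, and of the second with $\eta$. Since $T$ is self-adjoint, both $\|\eta'\|^2$ and $\|\eta\|^2$ are bounded by $C^n \langle T^M \eta,\eta' \rangle$. Thus
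\begin{equation} \label{eqn:lower}
 \|\eta\| \, \|\eta'\| \le C^n \langle T^M \eta,\eta' \rangle ~.
\end{equation}
Note that the constant in this estimate does not depend on the size of $U$.

Let $Q(t) = \prod_{i=1}^d (t-a_i)$ with $a_i \in [-1,1]$, and divide with remainder:
\[
 t^M = Q(t) D(t) + R(t)~, \qquad \deg R < d ~.
\]
The quotient $D(t)$ is the sum of all monomials of degree $M-d$ in the $d+1$ variables $a_1,\ldots,a_d,t$. This is seen by expanding $t^M/Q(t) = t^{M-d} \prod_i (1-a_i/t)^{-1}$ at infinity. There are $\binom{M}{d} \le 2^M$ such monomials, so $|D| \le 2^M$ on $[-1,1]$. By (\ref{eqn:orth}) and the spectral theorem,
\[
 \langle T^M \eta,\eta' \rangle = \langle Q(T) D(T) \eta, \eta' \rangle \le 2^M \sup_\Sigma |Q| ~\|\eta\| \, \|\eta'\| ~.
\]
Comparison with (\ref{eqn:lower}) gives $\sup_\Sigma |Q| \ge C^{-n} 2^{-rn}$.
\end{proof}

If (d) fails, then the hypothesis of Lemma \ref{lem:lower} is satisfied for every $d$. Hence
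\[
 \capa \Sigma = \lim_{d \to \infty} e_d(\Sigma)^{1/d} \ge (2^r C)^{-r} > 0~,
\]
and (c) fails.

\subsection{The ergodic case}

Assume that $G_S = G$, that the action is ergodic, and that (d) holds. For every nonempty open $U \subset X$, the invariant set $GU$ has positive measure, and is therefore conull. Applying this to a countable base, we see that almost every orbit is dense. By (d), almost every orbit is compact. Hence $X = Gx = S^N x$ for some $x$. The stabilizer $L$ of $x$ satisfies $G = S^N L$, so it is cocompact.

It remains to derive (a) when $m$ is concentrated on an orbit $G/L$ with $L$ cocompact. This is the classical argument of \cite{GGP}. There is only one quasi-invariant measure class on $G/L$ \cite[Appendix B.1]{BHV}, so $\kappa \simeq {\rm Ind}_L^G \mathbf{1}$. Realize this representation on functions $F$ on $G$ that transform by a fixed positive character of $L$ under right translations. For $\varphi \in C_c(G)$,
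\[
 \kappa(\varphi)F(g) = \int_G \varphi(gh^{-1}) \Delta(h)^{-1} F(h) \, dh ~.
\]
The ${\rm L}^2$-norm of $F$ over a given compact subset of $G$ is bounded by a constant times $\|F\|$. The image of the unit ball under $\kappa(\varphi)$ is thus uniformly bounded and equicontinuous on compact sets. Since some compact subset of $G$ maps onto $G/L$, the Arzel\`a--Ascoli theorem shows that $\kappa(\varphi)$ is compact. As $C_c(G)$ is dense in $C^*(G)$, (a) follows. \qed

\section{Countable duals versus regional ellipticity}

Condition (c) of Theorem \ref{thm:main_grp} has two parts, and we now examine each of them. The first result shows that regional ellipticity is the strongest consequence of a countable dual that is inherited by closed cocompact subgroups. The proof uses the Krasner--Kaloujnine embedding into a wreath product. The target group is a relative of the horocycle stabilizer of a tree, whose dual was determined in \cite{Ne}.

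\begin{thm} \label{thm:embed}
For a second countable locally compact group $G$, the following are equivalent:
\begin{enumerate}
\item[(a)] $G$ is regionally elliptic.
\item[(b)] $G$ is isomorphic to a closed cocompact subgroup of a second countable locally compact group with countable dual.
\item[(c)] $G$ is isomorphic to a closed subgroup of such a group.
\end{enumerate}
\end{thm}

\begin{proof}
$(b) \Rightarrow (c)$ is trivial, and $(c) \Rightarrow (a)$ follows from Theorem \ref{thm:main_grp} and Remark \ref{rem:amenable}.

For $(a) \Rightarrow (b)$, let $(K_n)$ be an exhaustion, and put $K = K_0$ and $\Omega = G/K$, with base point $o = K$. Call the finite sets $gK_n/K \subset \Omega$ the $n$-blocks. They partition $\Omega$, and the blocks $B_n = K_n/K$ increase to $\Omega$. Let $P$ be the group of all permutations of $\Omega$ that permute the $n$-blocks, for every $n$. It is a closed subgroup of ${\rm Sym}(\Omega)$ in the topology of pointwise convergence. The stabilizer $P_n$ of the set $B_n$ in $P$ is open. It preserves every $B_k$ with $k \ge n$, hence has finite orbits and is compact. Consequently,
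\[
 W = K^\Omega \rtimes P~, \qquad (c,p)(c',p') = (c \cdot (c' \circ p^{-1}), pp')~,
\]
is a second countable locally compact group, with compact open subgroups $W_n = K^\Omega \rtimes P_n$. It acts on $\Omega$ through $P$.

Choose a section $\tau : \Omega \to G$ with $\tau(o) = e$. For $g \in G$, let $p_g \in P$ be left translation by $g$, and let
\[
 c_g(\omega) = \tau(\omega)^{-1} g \, \tau(g^{-1}\omega) \in K ~.
\]
Then $c_{gh}(\omega) = c_g(\omega) c_h(g^{-1}\omega)$, so $\theta(g) = (c_g,p_g)$ defines a homomorphism $G \to W$. It is continuous since $g \mapsto g^{-1}\omega$ is locally constant. We have $\theta^{-1}(W_0) = K$, and $c_g(o) = g$ for $g \in K$. Thus $\theta$ is injective, and it maps $K$ homeomorphically onto $\theta(G) \cap W_0$. As this intersection is compact and $W_0$ is open, $\theta$ is an isomorphism onto a closed subgroup. Transitivity of $G$ on $\Omega$ gives $W = \theta(G) W_0$, so the subgroup is cocompact.

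We show that $\widehat W$ is countable. Let $N_n$ be the group of all elements of $W$ that map each $n$-block to itself. It is a compact normal subgroup, and
\[
 N_n = \prod_{B} L_B~,
\]
where $B$ runs through the $n$-blocks, and $L_B$ consists of the $(c,p) \in W$ with $c(\omega) = e$ and $p\omega = \omega$ for $\omega \notin B$. Note that $w L_B w^{-1} = L_{wB}$ for $w \in W$. The union of the $N_n$ is dense in $W$. Indeed, a given $w \in W$ preserves $B_n$ for large $n$, and the element of $L_{B_n}$ agreeing with $w$ on $B_n$ converges to $w$.

Let $\pi$ be a nontrivial irreducible representation of $W$. By density, $\pi|_{N_n}$ is nontrivial for some $n$, so it contains a nontrivial $\sigma \in \widehat{N_n}$. Let $Z$ be the set of $n$-blocks $B$ for which $\sigma|_{L_B}$ is nontrivial. It is nonempty, because the $L_B$ generate a dense subgroup of $N_n$. It is finite, because each identity neighborhood contains all but finitely many $L_B$, and the unitary group of $\cH_\sigma$ has no small subgroups.

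Let $W_\sigma$ be the stabilizer of the class of $\sigma$ under conjugation. It is the stabilizer of the character of $\sigma$, hence closed. Its index is countable, so it is open by Baire's theorem. Choose $k$ such that $B_k$ contains all blocks in $Z$. Every element of $W_\sigma$ permutes $Z$, and thus maps some point of $B_k$ into $B_k$. Hence $W_\sigma \subset W_k$, and $W_\sigma$ is compact.

The $\sigma$-isotypic subspace of $\pi|_{N_n}$ carries a representation $\rho$ of $W_\sigma$. Its translates, indexed by $W/W_\sigma$, are mutually orthogonal, and they span $\cH_\pi$ by irreducibility. Therefore $\pi \simeq {\rm Ind}_{W_\sigma}^W \rho$, and $\rho$ is irreducible since $\pi$ is. There are countably many choices of $n$, of $\sigma \in \widehat{N_n}$, and of $\rho \in \widehat{W_\sigma}$.
\end{proof}

The second part of the criterion refers to infinite paths, and one might hope for a simpler test. The next theorem rules out every test that is Borel in the group. We write ${\rm Sub}(E)$ for the compact metrizable space of closed subgroups of a second countable locally compact group $E$, with the Chabauty topology.

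\begin{thm} \label{thm:nonborel}
There is a second countable, totally disconnected, regionally elliptic group $E$ such that the set $\{ G \in {\rm Sub}(E) : \widehat G \mbox{ is countable} \}$ is not analytic. In particular, this set is not Borel.
\end{thm}

\begin{proof}
Let $A = \bigoplus_{\NN} \mathbb{F}_2$, a discrete group with dual $\widehat A = \mathbb{F}_2^{\NN}$. Let $K$ be the profinite group of lower unitriangular $\NN \times \NN$ matrices over $\mathbb{F}_2$, acting on $\widehat A$ by $(kv)_j = \sum_{i \le j} k_{ji} v_i$. By duality, $K$ acts continuously on $A$, preserving the span of the first $n$ basis vectors for every $n$. Thus $E = A \rtimes K$ is regionally elliptic.

For a strict linear order $\prec$ on $\NN$, write $i \lhd j$ if both $i<j$ and $i \prec j$. This relation is transitive, so
\[
 K_\prec = \{ k \in K : k_{ji} = 0 \mbox{ unless } i = j \mbox{ or } i \lhd j \}
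\]
is a closed subgroup of $K$. Put $G_\prec = A \rtimes K_\prec$. Let $R_n \subset K$ consist of the matrices whose first $n$ rows agree with those of the identity. The $R_n$ form a neighborhood base at the identity of $E$, and $G_\prec R_n$ depends only on the restriction of $\prec$ to the first $n$ integers. Hence the map $\prec \; \mapsto G_\prec$ into ${\rm Sub}(E)$ is continuous.

The orbits of the compact group $K_\prec$ in $\widehat A$ are closed, so Mackey's theorem applies \cite[Section 6.6]{Fo}. It identifies the dual of $G_\prec$ with the disjoint union, over these orbits, of the duals of the stabilizers in $K_\prec$. The stabilizers are compact and metrizable. Thus $G_\prec$ has countable dual iff there are countably many orbits.

We determine the orbits. For $v \in \widehat A$, let $M(v)$ be the set of $\lhd$-minimal elements of $\{ i : v_i = 1 \}$, and let $M^+(v) = \{ j : i \lhd j \mbox{ for some } i \in M(v) \}$. Since $\lhd$ is transitive and well-founded, $j \in M^+(v)$ iff $v_i = 1$ for some $i \lhd j$. For $k \in K_\prec$,
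\[
 (kv)_j = v_j + \sum_{i \lhd j} k_{ji} v_i ~,
\]
and the entries $k_{ji}$ occurring here can be chosen freely. The orbit of $v$ therefore consists of the vectors that equal $1$ on $M(v)$, are arbitrary on $M^+(v)$, and vanish elsewhere. These are exactly the $v'$ with $M(v') = M(v)$. Every $\lhd$-antichain $M$ equals $M(\mathbf{1}_M)$, so the orbits correspond bijectively to the antichains.

A subset of $\NN$ is an antichain iff its increasing enumeration is $\prec$-decreasing. If $\prec$ is a well-order, all antichains are finite, so there are countably many. Otherwise there is an infinite $\prec$-decreasing sequence, and it has a subsequence that increases in the usual order. This gives an infinite antichain, whose subsets provide uncountably many antichains.

Hence $G_\prec$ has countable dual iff $\prec$ is a well-order. The set of well-orders of $\NN$ is not analytic \cite[32.B]{Ke}, whereas continuous preimages of analytic sets are analytic.
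\end{proof}

We close with two consequences concerning lattices and homogeneous spaces. The first is Theorem \ref{thm:embed} for discrete groups.

\begin{cor}
A countable group is a cocompact lattice in some second countable locally compact group with countable dual iff it is locally finite.
\end{cor}

The second is the transitive case of Theorem \ref{thm:main}. It is a converse to the theorem of Gelfand, Graev and Piatetski-Shapiro \cite{GGP} on the discreteness of the spectrum of a compact quotient.

\begin{cor} \label{cor:ggp}
Let $G$ be compactly generated, and let $L \subset G$ be a closed subgroup. The representation of $G$ on ${\rm L}^2(G/L)$ has countable support iff $G/L$ is compact.
\end{cor}

\begin{rem}
Compact generation cannot be omitted from Corollary \ref{cor:ggp}, as Fell's group with $L = \{e\}$ shows. Nor is it enough to assume that the representation is a countable direct sum of irreducibles. The regular representation of the real $ax+b$ group is such a sum, but it weakly contains a continuum of characters.
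\end{rem}

\begin{rem}
The criterion of Theorem \ref{thm:main_grp} is expressed through the branching rules of compact groups. It is not a classification of the groups in question up to isomorphism, and Theorem \ref{thm:nonborel} limits the form that a more explicit description could take. Further algebraic restrictions may still hold. For example, we do not know whether every nontrivial group with countable dual has a nontrivial compact normal subgroup, as the examples in this paper do.
\end{rem}

\end{document}
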